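\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage[hmargin=1.08in,vmargin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}
\newcommand{\nn}{\mathfrak n}
\newcommand{\hh}{\mathfrak h}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}

\title{Existence and approximation of oper structures on a curve}
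\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group and $X$ a smooth projective curve over an algebraically closed field of characteristic zero. We show that every meromorphic $G$-connection on $X$, irreducible or not, has a generic oper structure. This answers a question of Frenkel--Zhu and Arinkin. Moreover, these structures satisfy weak approximation and, over $\C$, a Runge theorem. On an open Riemann surface, every flat $G$-bundle has an oper structure without any singular points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
An oper structure on a $G$-connection plays the role that a cyclic vector plays for a system of linear differential equations. Frenkel and Zhu \cite[Theorem~1]{FZ} showed that such a structure always exists over a formal punctured disc. They also recorded the expectation that a flat $G$-bundle on a projective curve has one if finitely many regular singularities are allowed \cite[Remark~3]{FZ}.

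Arinkin \cite{Ar} confirmed this for irreducible meromorphic connections. For a general connection, his theorem gives only a \emph{possibly degenerate} oper structure, in which some simple root components may vanish identically. He left open whether the degeneracy can always be avoided \cite[Section~1.2]{Ar}. Beraldo, Kazhdan and Schlank \cite{BKS} answered this question for semisimple local systems when $G$ is classical. In this paper we answer it for all groups and all connections. We also show that the local behavior of the oper structure can be prescribed.

Let $k$ be an algebraically closed field of characteristic zero, $X$ a smooth connected projective curve over $k$, and $F=k(X)$. Let $G$ be a connected reductive group over $k$, with a Borel subgroup $B$ and a maximal torus $T\subset B$. Denote the simple roots by $\alpha_1,\dots,\alpha_r$ and choose nonzero root vectors $f_i\in\g_{-\alpha_i}$. A meromorphic $G$-connection is given by a form $A\in\g\otimes\Omega_{F/k}$, and $g\in G(F)$ acts by
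\[
  A\longmapsto A^g:=\Ad(g^{-1})A+g^{-1}dg .
\]
Thus $(A^g)^h=A^{gh}$.

\begin{definition}\label{def:oper}
An \emph{oper structure} on $A$ is a point $\varphi=gB\in(G/B)(F)$ such that
\begin{equation}\label{eq:oper}
  A^g=\sum_{i=1}^r u_if_i+\beta,
\end{equation}
where $\beta$ takes values in $\bb=\operatorname{Lie}B$ and all the $1$-forms $u_i$ are nonzero.
\end{definition}

These are the generic oper structures of \cite{Ar,BKS}. The condition does not depend on the lift $g$. Since $G/B$ is projective, $\varphi$ is a morphism $X\to G/B$, so it has a jet of any order at every point. The same definition applies over the completion $\widehat F_x$ at $x\in X$. It also applies on a Riemann surface, where $\varphi$ is a holomorphic map, $g$ is a local holomorphic lift, and no $u_i$ may vanish on a nonempty open set. A \emph{branch point} of $\varphi$ is a point, not a pole of $A$, at which some $u_i$ vanishes for a lift $g$ that is regular there. Branch points are also called apparent singularities.

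The main theorem removes the irreducibility hypothesis from \cite[Corollary~1.1]{Ar}.

\begin{theorem}\label{thm:main}
Every meromorphic $G$-connection on $X$ has an oper structure.
\end{theorem}

It is the case $S=\varnothing$ of the following weak approximation theorem, in which $S$ may contain poles of $A$ of any type.

\begin{theorem}\label{thm:weak}
Let $S\subset X$ be finite and let $n\geq0$. For each $x\in S$, let $\widehat\varphi_x$ be an oper structure on $A$ over $\widehat F_x$. Then there is an oper structure on $A$ over $F$ that has the same $n$-jet as $\widehat\varphi_x$ at every $x\in S$.
\end{theorem}

Both statements will be deduced from an analytic one. A \emph{bordered domain} in a Riemann surface is a compact subsurface $Z$ with smooth boundary, possibly empty or disconnected, each component of which has nonempty boundary. We write $Z^\circ$ for its interior. We say that $\varphi$ can be \emph{approximated on $Z$} by maps of a given class if, for every finite $S\subset Z^\circ$ and every $n$, it is a uniform limit on $Z$ of maps of that class having the same $n$-jets as $\varphi$ along $S$.

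\begin{theorem}\label{thm:runge}
Let $k=\C$, and let $\varphi$ be a holomorphic oper structure on $A$ near a bordered domain $Z\subset X$. Assume that $\partial Z$ contains no pole and no branch point. Let $W\subset X$ be an open set, in the classical topology, that meets every component of $X\setminus Z$. Then $\varphi$ can be approximated on $Z$ by algebraic oper structures on $X$, each of whose branch points either lies in $W$ or is a branch point of $\varphi$ in $Z$.
\end{theorem}

\begin{remark}
Consider a flat $G$-bundle on a compact Riemann surface $X$, and let $W\subset X$ be any disc. The induced bundle for the adjoint group is algebraically trivial away from one point of $W$ \cite{DSi}. Theorem~\ref{thm:runge} with $Z=\varnothing$ therefore gives an oper structure all of whose singular points lie in $W$. They are regular singularities, because the underlying connection is holomorphic there. This is a sharpened form of the statement expected in \cite{FZ}.
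\end{remark}

On a compact surface, singular points cannot be avoided in general \cite[Remark~3]{FZ}. On a noncompact surface they can.

\begin{theorem}\label{thm:open}
Let $k=\C$.
\begin{enumerate}
\item Every flat holomorphic $G$-bundle on a connected open Riemann surface has a holomorphic oper structure without branch points.
\item If $G$ is adjoint and $U$ is a smooth connected affine curve, then every homomorphism $\pi_1(U)\to G$ is the monodromy of an algebraic $G$-oper that has no singular points on $U$.
\end{enumerate}
\end{theorem}

In (2), the singularities at infinity are allowed to be irregular.

\subsection{Relation with earlier work}
For $GL_n$, Theorem~\ref{thm:main} is the cyclic vector theorem. For general $G$, Arinkin degenerates connections to Higgs fields and uses the properness of Drinfeld's compactification. Nondegeneracy is an open condition and may be lost in such a limit; irreducibility is what rules this out. The contractibility theorems of \cite{BKS} for classical groups, and of \cite{GLC} for irreducible local systems, describe the homology of spaces of oper structures. They do not decide whether a non-semisimple local system has a nondegenerate one. Indeed, by \cite{BKS}, the Borel--Moore homology of that space vanishes for classical $G$. For recent work on apparent singularities in type $A$, see \cite{DDX,DFT}. We use none of these results. We do use the local theorem of \cite{FZ}, at the poles of $A$.

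Our method comes from the work of Kashyap and Singh \cite{KS} on $q$-difference connections over a formal punctured disc. They construct a right inverse to the linearized Lang map with a bounded loss of valuation. In a deep congruence subgroup, the quadratic error gains more valuation than the inverse loses. Hence a small change of the connection, chosen to have the desired shape, is a gauge transformation \cite[Section~4]{KS}. On a bordered domain, gauge orbits are no longer open, because of monodromy and Stokes data. We show that the same mechanism makes them open modulo finitely many directions, and that these directions can be chosen to preserve the form \eqref{eq:oper}.

Several other ingredients have known sources. Our right inverse is the linearization of the Drinfeld--Sokolov reduction \cite{DS}, and is an infinitesimal inversion in the sense of Gromov \cite[Section~2.3]{Gro}. Combining Runge approximation with a finite-dimensional correction of periods goes back to Gunning and Narasimhan \cite{GN}; we follow the scheme of Alarc\'on and Forstneri\v c \cite{AF}. For the trivial $Sp_4$-connection, oper structures come from Legendrian curves in $\mathbb P^3$. Existence and approximation of such curves were proved in \cite{Br,AFL} by means of an explicit parametrization. Theorem~\ref{thm:runge} is an analog, for a differential equation, of the tight approximation property of Benoist and Wittenberg \cite{BW}.

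\subsection{Ideas of the proofs}
The proof of Theorem~\ref{thm:runge} has two steps. We first extend $\varphi$ approximately to the complement of finitely many points, and then fill in these points.

For the first step, put $A$ in the form \eqref{eq:oper} near $Z$, and continue this form along arcs that carry the topology of the punctured curve (Lemma~\ref{lem:arc}). We then approximate $\beta$ by a form defined on the whole punctured curve. Proposition~\ref{prop:gauge} allows us to do so without changing the gauge class. This gives Proposition~\ref{prop:extension}.

The resulting map may have essential singularities at the punctures. On a thin annulus around a puncture, and in a flat frame, it is given by a map $\mathsf n$ into the opposite unipotent group $N_-$, with
\[
  \mathsf n^{-1}d\mathsf n=\sum_i w_if_i .
\]
If the forms $w_i$ extend inward with a pole at the center only, then $\mathsf n$ is meromorphic there, because $N_-$ is unipotent. Such forms are dense. In Proposition~\ref{prop:filling} we show that a small deformation of $\varphi$ reaches one of them. Finally, Proposition~\ref{prop:convergent} replaces formal oper structures by convergent ones, which gives Theorem~\ref{thm:weak}.

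\subsection*{Organization}
Section~\ref{sec:prelim} contains the right inverse and the convergence result. Section~\ref{sec:gauge} treats the gauge action on a bordered domain. The two steps above occupy Sections~\ref{sec:extension} and~\ref{sec:filling}, and Theorems~\ref{thm:main}--\ref{thm:runge} are proved at the end of the latter. Section~\ref{sec:open} deals with open Riemann surfaces.

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
Definition~\ref{def:oper} depends only on the image of $A$ in the adjoint Lie algebra. We therefore assume that $G$ is adjoint, so that the simple roots identify $T$ with $\mathbb G_m^r$. Except in the proof of Theorem~\ref{thm:weak}, we take $k=\C$.

Let $\g=\bigoplus_j\g_j$ be the grading by height. Thus $\bb=\g_{\geq0}$ and $\nn_-=\operatorname{Lie}N_-=\g_{<0}$, and $\g_{\geq-1}$ is $B$-stable. We write $\xi_{(j)}$ for the component of $\xi$ in $\g_j$. Call $u=\sum u_if_i\in\g_{-1}$ \emph{regular} if all $u_i$ are nonzero. A regular element is $T$-conjugate to $f=\sum f_i$. The representation theory of the principal $\mathfrak{sl}_2$ then gives
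\begin{equation}\label{eq:sl2}
  [u,\g_{j+1}]=\g_j\qquad(u\text{ regular},\ j\leq-1).
\end{equation}
Put $\nabla_A\xi=d\xi+[A,\xi]$. Then
\begin{equation}\label{eq:expansion}
  A^{\exp\xi}=A+\nabla_A\xi+Q_A(\xi),
  \qquad
  Q_A(\xi)=\sum_{j\geq1}\frac{(-\ad\xi)^j}{(j+1)!}\,\nabla_A\xi .
\end{equation}

We use the following facts about an open Riemann surface $Y$. Holomorphic principal bundles on $Y$ with connected structure group are trivial \cite{Gra}. In particular, a holomorphic map $Y\to G/B$ lifts to $G$. Every divisor on $Y$ is the divisor of a meromorphic $1$-form \cite[\S26]{Fo}. We identify forms with functions by means of a nowhere vanishing holomorphic form $\omega$.

We also use the Mergelyan--Bishop theorem \cite{Bi}. Let $K\subset Y$ be compact, and assume that $Y\setminus K$ has no relatively compact component. Then every continuous function on $K$ that is holomorphic in $K^\circ$ is a uniform limit of holomorphic functions on $Y$. One may allow poles on a finite set $S\subset K^\circ$ and require the error to vanish there to a given order $m$. To see this, subtract a meromorphic function on $Y$ with poles only in $S$ and the same expansions there to order $m$, and divide by a function with divisor $mS$.

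\subsection{A right inverse}
\begin{lemma}\label{lem:inverse}
Let $A=\theta+\beta$ be meromorphic on an open Riemann surface. Here $\theta=\sum\theta_if_i$ is generically regular and $\beta$ takes values in $\bb$. There is a linear differential operator $R_A$ from $\g$-valued forms to $\g$-valued functions such that
\begin{equation}\label{eq:inverse}
  \nabla_AR_A\eta\equiv\eta\pmod{\bb}.
\end{equation}
Its coefficients are universal polynomials in the $\theta_i^{\pm1}$, the components of $\beta$, and their derivatives. In particular, $R_A$ is holomorphic wherever $A$ is holomorphic and $\theta$ is regular. At any point, it lowers the order of vanishing by at most a constant. This constant depends only on $G$ and on bounds for $|\ord\theta_i|$ and for the pole order of $\beta$.
\end{lemma}

\begin{proof}
By \eqref{eq:sl2}, we can choose right inverses $J:\g_j\to\g_{j+1}$ to $\ad f$ for $j\leq-1$. Write $\theta=\Ad(t)f\cdot\omega$ with $t$ a meromorphic $T$-valued function, and put $J_\theta=\omega^{-1}\Ad(t)J\Ad(t)^{-1}$. This is a right inverse to $\ad\theta$. Let the components of $\xi=R_A\eta$ in the lowest degree and in positive degrees be zero. Define the others in increasing order by
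\[
  \xi_{(j+1)}=J_\theta\Bigl(\eta_{(j)}-d\xi_{(j)}-\sum_{i\geq0}[\beta_{(i)},\xi_{(j-i)}]\Bigr),
  \qquad j\leq-1 .
\]
This equation says that $(\nabla_A\xi)_{(j)}=\eta_{(j)}$. The remaining assertions follow from the formula.
\end{proof}

The same formula defines $R_A$ for smooth forms on an interval on which $\theta$ is regular, and \eqref{eq:inverse} still holds.

\subsection{Convergent oper structures}
A formal gauge transformation may diverge at an irregular singular point. The next result shows that this causes no difficulty for oper structures.

\begin{proposition}\label{prop:convergent}
Let $A$ be meromorphic near $0\in\C$, and let $\widehat\varphi$ be an oper structure on $A$ over $\C((z))$. For every $n$, there is a holomorphic oper structure on $A$ near $0$ with the same $n$-jet as $\widehat\varphi$.
\end{proposition}

\begin{proof}
Lift $\widehat\varphi$ to $\widehat g\in G(\C[[z]])$, and let $\widehat u_i$ be the forms in \eqref{eq:oper}. Choose $c\geq1$ larger than the pole order of $A$ and than all $|\ord\widehat u_i|$. Let $c'\geq0$ be the corresponding constant of Lemma~\ref{lem:inverse}. Let $l>2c'+c+n$ be an integer, to be increased below. Choose a holomorphic germ $g_0\equiv\widehat g\pmod{z^{l+c}}$. By \eqref{eq:expansion}, $A_0:=A^{g_0}$ is congruent to $A^{\widehat g}$ modulo $z^l$. Hence
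\[
  A_0=\theta+\beta_0+e_0,
\]
where $\theta=\sum\theta_if_i$ satisfies $\ord\theta_i=\ord\widehat u_i$, the form $\beta_0$ is $\bb$-valued, and $e_0$ is $\nn_-$-valued with $\ord e_0\geq l$.

Keeping $\theta$ fixed, define $A_j=\theta+\beta_j+e_j$, with $\beta_j$ in $\bb$ and $e_j$ in $\nn_-$, by
\[
  \xi_j=-R_{\theta+\beta_j}e_j,\qquad A_{j+1}=A_j^{\exp\xi_j}.
\]
By \eqref{eq:expansion} and \eqref{eq:inverse}, $e_{j+1}$ is the $\nn_-$-component of $[e_j,\xi_j]+Q_{A_j}(\xi_j)$. If $\ord e_j\geq l$, then
\[
  \ord\xi_j\geq l-c'>n,\qquad
  \ord\nabla_{A_j}\xi_j\geq l-c'-c>0,\qquad
  \ord e_{j+1}\geq2l-2c'-c\geq l .
\]
By induction, all of $e_j$, $\xi_j$, $\nabla_{A_j}\xi_j$ and $\beta_j-\beta_0$ are holomorphic on one fixed disc.

For small $\rho>0$, let $\|\cdot\|_j$ be the supremum norm on $|z|\leq\rho(1+2^{-j})$. Suppose that $\|\beta_j-\beta_0\|_j\leq1$ and $\|e_j\|_j\leq1$. Lemma~\ref{lem:inverse}, the Cauchy estimates and the maximum principle give
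\[
  \|e_j\|_j+\|\xi_j\|_{j+1}+\|\nabla_{A_j}\xi_j\|_{j+1}
  \leq\delta_j:=C_0(2^j/\rho)^{\nu}\|e_j\|_j .
\]
Here $C_0$ is independent of $j$ and $\rho$, and $\nu\geq1$ depends only on $G$ and $c$. If $\delta_j\leq1$, it follows that
\[
  \|\beta_{j+1}-\beta_j\|_{j+1}\leq C_1\delta_j,
  \qquad
  \delta_{j+1}\leq C_0C_1(2^{j+1}/\rho)^\nu\delta_j^2,
\]
where $C_1\geq1$ depends only on $G$.

Since $\nu$ does not depend on $l$, we may assume that $l>2\nu$. We have $\delta_0=O(\rho^{l-\nu})$. Thus, for small $\rho$,
\[
  C_0C_1(4/\rho)^\nu\delta_0\leq1,\qquad 2C_1\delta_0\leq1 .
\]
Induction now gives $\delta_j\leq2^{-\nu j}\delta_0$, together with the bounds assumed above, for all $j$. The product $g=g_0\exp\xi_0\exp\xi_1\cdots$ converges uniformly on $|z|\leq\rho$, and $A^g=\theta+\lim\beta_j$. So $gB$ is an oper structure. It has the required jet because $\ord\xi_j>n$ for all $j$.
\end{proof}

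\section{The gauge action on a bordered domain}\label{sec:gauge}
This section provides the substitute for the quasi-openness theorem of \cite{KS}. We begin with the form of Graves' theorem \cite{Grv} in which it will be applied. Recall that a bounded operator between Banach spaces whose range has finite codimension has closed range. Recall also that finiteness of the codimension is preserved under compact perturbations.

\subsection{A density lemma}
\begin{lemma}\label{lem:density}
Let $E$, $P$ and $V$ be Banach spaces. Let $\Psi$ be a $C^1$ map from a neighborhood of $(0,a_0)\in E\times P$ to $V$, with $\Psi(0,a_0)=0$. Assume that, at this point, $d\Psi$ is surjective and $d\Psi(E)$ has finite codimension in $V$. Let $P'\subset P$ be a dense affine subspace. Then every neighborhood of $(0,a_0)$ contains a zero $(e,a)$ of $\Psi$ with $a\in P'$.
\end{lemma}

\begin{proof}
The vector space underlying $P'$ is dense in $P$, so it maps onto the finite-dimensional space $V/d\Psi(E)$. Hence it contains a finite-dimensional subspace $L$ such that $D=d\Psi|_{E\times L}$ is surjective. By the open mapping theorem, there is a constant $C$ such that each $v\in V$ has a preimage under $D$ of norm at most $C\|v\|$.

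For $a'\in P'$ and $(e,\lambda)\in E\times L$, put $\Psi'(e,\lambda)=\Psi(e,a'+\lambda)$. There is a ball around $0$ on which $\Psi'-D$ has Lipschitz constant at most $1/(2C)$ for all $a'$ near $a_0$. Set $x_0=0$ and $x_{j+1}=x_j+y_j$, where $Dy_j=-\Psi'(x_j)$ and $\|y_j\|\leq C\|\Psi'(x_j)\|$. As long as the sequence stays in the ball, $\|\Psi'(x_{j+1})\|\leq\frac12\|\Psi'(x_j)\|$. For $a'$ close enough to $a_0$, it therefore does stay there, and it converges to a zero of $\Psi'$ of norm at most $2C\|\Psi(0,a')\|$. This bound tends to $0$ as $a'\to a_0$.
\end{proof}

\subsection{The differential Lang map}\label{sec:lang}
Let $Z$ be a bordered domain in an open Riemann surface. Let $A_0=\theta+\beta_0$ be as in Lemma~\ref{lem:inverse}, defined near $Z$, and write $\nabla=\nabla_{A_0}$. Suppose that a finite set $S\subset Z^\circ$ contains all poles of $A_0$ and all zeros of the $\theta_i$ in $Z$. Choose $c\geq1$ that bounds the orders of these poles and zeros, as well as the loss of order under $R_{A_0}$ along $S$. Fix $m\geq2c$.

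Let $\cA^j(Z)$ be the Banach algebra of $C^j$ functions on $Z$ that are holomorphic in $Z^\circ$. For a subspace $\hh\subset\g$, put
\begin{align*}
  \cE_m&=\{\xi\in\cA^1(Z)\otimes\g:\ \ord_x\xi\geq m\text{ for }x\in S\},\\
  \cF_m(\hh)&=\{\eta\in\cA^0(Z)\omega\otimes\hh:\ \ord_x\eta\geq m\text{ for }x\in S\}.
\end{align*}
By \eqref{eq:expansion}, the formula
\[
  \cL(\xi)=A_0^{\exp\xi}-A_0
\]
defines a holomorphic map $\cE_m\to\cF_{m-c}(\g)$ whose derivative at $0$ is $\nabla$.

\begin{proposition}\label{prop:gauge}
Let $\hh\supset\bb$ be a subspace of $\g$, and put $V_\hh=\nabla\cE_m+\cF_{m-c}(\hh)$.
\begin{enumerate}
\item The subspaces $\nabla\cE_m$ and $V_\hh$ are closed and have finite codimension in $\cF_{m-c}(\g)$.
\item The map $\cL$ takes values in $V_\hh$.
\end{enumerate}
Consequently, $(\xi,\beta)\mapsto\cL(\xi)-\beta$ is a holomorphic map $\cE_m\times\cF_{m-c}(\hh)\to V_\hh$ with surjective derivative at the origin.
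\end{proposition}

\begin{proof}
The range of $d:\cE_m\to\cF_{m-c}(\g)$ is defined by finitely many linear conditions. They concern the periods, the jets along $S$, and the integrals between points of $S$ in the same component. The operator $\ad A_0:\cE_m\to\cF_{m-c}(\g)$ is compact, because the inclusion $\cA^1(Z)\to\cA^0(Z)$ is compact. This proves (1).

Let $\eta\in\cF_{m+c}(\g)$ be holomorphic near $Z$. Then $R_{A_0}\eta\in\cE_m$, and \eqref{eq:inverse} gives
\[
  \eta-\nabla R_{A_0}\eta\in\cF_{m-c}(\bb).
\]
Thus $\eta\in V_\hh$. Such forms are dense in $\cF_{m+c}(\g)$, by the Mergelyan--Bishop theorem in a collar neighborhood of $Z$. Since $V_\hh$ is closed, it contains $\cF_{m+c}(\g)$. For $\xi\in\cE_m$, the quadratic term satisfies
\[
  Q_{A_0}(\xi)\in\cF_{2m-c}(\g)\subset\cF_{m+c}(\g),
\]
because $m\geq2c$. This proves (2).
\end{proof}

\section{From a bordered domain to a punctured curve}\label{sec:extension}
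Here we extend an oper structure, up to a small error, to a larger open surface of finite topological type.

\subsection{Extension along an arc}
Call a smooth path $\mathsf n$ in $N_-$ \emph{regular} if $\mathsf n^{-1}\mathsf n'$ is everywhere a regular element of $\g_{-1}$. The following is a variant of the Chow--Rashevskii theorem.

\begin{lemma}\label{lem:arc}
Given germs of regular paths at $0$ and at $1$, there is a regular path $[0,1]\to N_-$ with these germs.
\end{lemma}

\begin{proof}
The path is determined by its initial point and by $u=\mathsf n^{-1}\mathsf n'$. First multiply the given germs of $u$ by cutoff functions, so that $u$ vanishes on a middle interval. In that interval, insert a compactly supported piece that is regular on a closed subinterval $I$, followed by its reverse. The subgroups $\exp(\C f_i)$ generate $N_-$. By inserting finitely many further pieces in the directions $f_i$, we can therefore give $\mathsf n(1)$ the prescribed value.

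Under a variation $\delta u$ with values in $\g_{-1}$, we have
\[
  \delta\mathsf n(1)\,\mathsf n(1)^{-1}=\int_0^1\Ad(\mathsf n(t))\,\delta u(t)\,dt .
\]
Suppose that $\lambda\in\nn_-^*$ kills these integrals for all $\delta u$ supported in $I$. Then it kills $\Ad(\mathsf n(t))\g_{-1}$ for $t\in I$. Differentiating repeatedly and using \eqref{eq:sl2}, we find that it kills $\Ad(\mathsf n(t))\g_j$ for all $j<0$. Hence $\lambda=0$. So the endpoint map is a submersion on some finite-dimensional space of variations supported in $I$.

A generic path in $\C$ misses $0$. An arbitrarily small perturbation of $u$, supported away from the endpoints, thus makes $u$ regular everywhere. By the implicit function theorem, a small variation supported in $I$ restores the value of $\mathsf n(1)$. This last variation preserves regularity, since the components of $u$ are bounded away from zero on $I$.
\end{proof}

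\subsection{Extension to the surface}
\begin{proposition}\label{prop:extension}
Let $Y$ be a connected open Riemann surface of finite topological type. Let $Z\subset Y$ be a nonempty bordered domain such that $Y\setminus Z$ has no relatively compact component. Let $A$ be meromorphic on $Y$, with all its poles in $Z^\circ$. Let $\varphi$ be an oper structure on $A$ near $Z$, without branch points on $\partial Z$. Then $\varphi$ can be approximated on $Z$ by oper structures on $Y$ whose branch points are exactly those of $\varphi$ in $Z$.
\end{proposition}

\begin{proof}
By the classification of surfaces, we can attach disjoint smooth arcs $\gamma_1,\dots,\gamma_s$ to $Z$ so that $Y$ is a regular neighborhood of
\[
  K=Z\cup\gamma_1\cup\dots\cup\gamma_s .
\]
The arcs meet $Z$ only at their endpoints, and transversally. Let $S\subset Z^\circ$ be a finite set containing the poles, the branch points in $Z$, and the points where jets are prescribed. Then $Y\setminus K$ has no relatively compact component, and $Y\setminus S$ deformation retracts onto $K\setminus S$.

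Lift $\varphi$ to a holomorphic map $g_0$ into $G$ near $Z$, and let $u_i$ be as in \eqref{eq:oper}. Choose meromorphic forms $\theta_i$ on $Y$ whose divisors are those of $u_i|_Z$. The ratios $u_i/\theta_i$ are holomorphic units near $Z$. After multiplying $g_0$ by a $T$-valued function, we may assume that $u_i=\theta_i$.

We next extend $g_0$ along an arc $\gamma_j$. Choose a flat frame $\sigma$ along the arc, that is, a $G$-valued function with $A^\sigma=0$. After multiplying it by a constant, $\sigma^{-1}\varphi$ lies in the big cell $N_-B/B$ at both endpoints. Near the endpoints it is then given by germs of regular paths. Join them by a regular path $\mathsf n$, using Lemma~\ref{lem:arc}. There is a unique $T$-valued function $t$ such that $A^{\sigma\mathsf nt}\equiv\theta$ modulo $\bb$ along $\gamma_j$. Near the endpoints, $\sigma\mathsf nt$ differs from $g_0$ by a right factor in the unipotent radical of $B$. We extend this factor smoothly along the arc. This extends $g_0$ to $K$ in such a way that
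\[
  A_0:=A^{g_0}=\theta+\beta_0
\]
on all of $K$, with $\beta_0$ taking values in $\bb$.

Choose $c$ and $m$ as in Section~\ref{sec:lang}, with $m$ larger than the order of the prescribed jets. Let $P$ be the Banach space of continuous $\bb$-valued multiples of $\omega$ on $K$ whose restriction to $Z$ lies in $\cF_{m-c}(\bb)$. For $(\xi,\beta)\in\cE_m\times P$, let $h_j:[0,1]\to G$ be the solution, along $\gamma_j$, of the ordinary differential equation
\[
  A_0^{h_j}=A_0+\beta,\qquad h_j(0)=\exp\xi(\gamma_j(0)).
\]
Near the origin, define $\Psi:\cE_m\times P\to V_\bb\times\g^s$ by
\[
  \Psi(\xi,\beta)=\Bigl(\cL(\xi)-\beta|_Z,\
  \bigl(\log\bigl(\exp(-\xi(\gamma_j(1)))\,h_j(1)\bigr)\bigr)_{j}\Bigr).
\]

We check the hypotheses of Lemma~\ref{lem:density}. By Proposition~\ref{prop:gauge}, the first component of $d\Psi$ is surjective, and $d\Psi(\cE_m)$ has finite codimension. It remains to reach each factor $\g$ by a form $\beta$ supported in the interior of the corresponding arc. For such a form, the derivative is $\zeta(1)$, where $\nabla\zeta=\beta$ and $\zeta(0)=0$. Given $v\in\g$, choose a smooth function $\zeta_0$ along the arc that vanishes near $0$, satisfies $\nabla\zeta_0=0$ near $1$, and has $\zeta_0(1)=v$. Put
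\[
  \zeta=\zeta_0-R_{A_0}\nabla\zeta_0 .
\]
Then $\zeta=\zeta_0$ near both endpoints, and $\nabla\zeta$ is $\bb$-valued by \eqref{eq:inverse}. Hence $d\Psi$ is surjective.

Let $P'$ consist of those $\beta\in P$ for which $\beta_0+\beta$ extends to a meromorphic form on $Y$ with poles only in $S$. By the Mergelyan--Bishop theorem, $P'$ is a dense affine subspace. Lemma~\ref{lem:density} gives an arbitrarily small zero $(\xi,\beta)$ of $\Psi$ with $\beta\in P'$. The connection $A'=\theta+\beta_0+\beta$ is then defined on $Y$.

The holomorphic solutions $g$ of $A^g=A'$ form a locally constant sheaf on $Y\setminus S$. The equation $\Psi(\xi,\beta)=0$ says that $g_0\exp\xi$ on $Z$ and $g_0h_j$ on the arcs form a section of this sheaf over $K\setminus S$. The section extends to $Y\setminus S$, and it is already holomorphic near $S$. We obtain a holomorphic map $g:Y\to G$ with $A^g=A'$. Thus $gB$ is an oper structure on $Y$. By the choice of $\theta$, it has the stated branch points. On $Z$ it equals $g_0\exp(\xi)B$, so it is close to $\varphi$ and has the prescribed jets.
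\end{proof}

\section{From a punctured curve to a projective curve}\label{sec:filling}
In this section we remove the essential singularities at the punctures and prove the theorems about $X$.

\subsection{Filling the punctures}
\begin{proposition}\label{prop:filling}
Let $x_1,\dots,x_s\in X$, with $s\geq1$, be points that are not poles of $A$. Let $\varphi$ be a holomorphic oper structure on $A$ over $X\setminus\{x_1,\dots,x_s\}$ with finitely many branch points. Let $Z$ be the complement of sufficiently small open coordinate discs centered at the $x_j$. Then $\varphi$ can be approximated on $Z$ by algebraic oper structures on $X$ that have the same branch points in $Z$ as $\varphi$.
\end{proposition}

\begin{proof}
We take the discs so small that their closures are disjoint and contain no pole and no branch point. Lift $\varphi$ to $g_0$ and put $A_0=A^{g_0}$. Choose $S$, $c$ and $m$ as in Section~\ref{sec:lang}, with $S$ and $m$ large enough to account for the prescribed jets.

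Choose a flat frame $\sigma$ near each closed disc. The complement of the big cell has real codimension two in $G/B$, so a generic translate of it misses the image of a given smooth circle. After multiplying $\sigma$ by constants, we may therefore assume that $\sigma^{-1}\varphi$ maps $\partial Z$ into $N_-B/B$. Let $\Delta$ be the union of slightly larger closed concentric discs, and put $\Sigma=\Delta\cap Z$. We arrange that $\Delta\cap S=\varnothing$, and that $\sigma^{-1}\varphi$ maps the union of annuli $\Sigma$ into the big cell. For small $\xi\in\cE_m$, we can write on $\Sigma$
\[
  \sigma^{-1}g_0\exp\xi=\mathsf n_\xi\,b_\xi,
  \qquad
  w(\xi):=(\mathsf n_\xi^{-1}d\mathsf n_\xi)_{(-1)},
\]
with $\mathsf n_\xi$ in $N_-$ and $b_\xi$ in $B$. Put
\[
  P=\cA^0(\Sigma)\,dz\otimes\g_{-1},\qquad H=\cA^0(\Delta)\,dz\otimes\g_{-1},
\]
where $z$ is the coordinate on each disc. Then $H$ is a closed subspace of $P$, and $w$ is a holomorphic map into $P$. To first order, $\mathsf n_\xi$ is obtained from $\mathsf n_0$ by right translation by the $\nn_-$-component of $\Ad(b_0)\xi$. Since $[\nn_-,\nn_-]\subset\g_{\leq-2}$, the derivative of $w$ at $0$ is
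\begin{equation}\label{eq:dw}
  \xi\longmapsto d\bigl((\Ad(b_0)\xi)_{(-1)}\bigr).
\end{equation}

Let $\hh=\g_{\geq-1}$ and $E=\cE_m\times\cF_{m-c}(\hh)\times H$. Near the point $(0,w(0))\in E\times P$, define
\[
  \Psi\bigl((\xi,\beta,h),a\bigr)=\bigl(\cL(\xi)-\beta,\ w(\xi)-h-a\bigr)\in V_\hh\times P .
\]
By Proposition~\ref{prop:gauge}, $d\Psi$ is surjective at this point.

We claim that $d\Psi(E)$ has finite codimension. This space contains $\cF_{m-c}(\hh)\times H$. It is therefore enough to show that the operator
\[
  \cE_m\longrightarrow\cF_{m-c}(\g_{\leq-2})\times P/H,
  \qquad
  \xi\longmapsto\Bigl((\nabla\xi)_{(\leq-2)},\ d\bigl((\Ad(b_0)\xi)_{(-1)}\bigr)\Bigr)
\]
has range of finite codimension. Replacing $\nabla$ by $d$ is a compact perturbation. After this replacement, the first component has range of finite codimension, and it vanishes on $\g_{-1}$-valued functions. On such a function $\xi=\sum\xi_if_i$, the second component is
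\[
  \sum_id(\chi_i\xi_i)f_i,\qquad\chi_i=\alpha_i(b_0)^{-1}.
\]
The range of $d:\cA^1(\Sigma)\to\cA^0(\Sigma)\,dz$ has finite codimension. So it remains to prove, for each $i$, that the functions of the form
\begin{equation}\label{eq:cousin}
  \chi_i\xi_i+\kappa,\qquad
  \xi_i\in\cA^1(Z)\text{ vanishing to order $m$ along $S$},\quad\kappa\in\cA^1(\Delta),
\end{equation}
have finite codimension in $\cA^1(\Sigma)$.

Let $L_i$ be the line bundle on $X$ obtained by gluing $\mathcal O(-mS)$ on $Z^\circ$ to $\mathcal O$ on $\Delta^\circ$ by means of $\chi_i$. A function $\psi\in\cA^1(\Sigma)$ defines a class in the finite-dimensional space $H^1(X,L_i)$. If this class is zero, then $\psi=\chi_i\xi_i+\kappa$, with $\xi_i$ a section of $\mathcal O(-mS)$ on $Z^\circ$ and $\kappa$ holomorphic on $\Delta^\circ$. We have $\partial Z\subset\Delta^\circ$ and $\partial\Delta\subset Z^\circ$. The equation therefore shows that $\xi_i$ and $\kappa$ are $C^1$ up to the boundary. Hence $\psi$ has the form \eqref{eq:cousin}, and the claim follows.

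Let $P'\subset P$ be the dense subspace of forms that are given by a Laurent polynomial on each annulus. By Lemma~\ref{lem:density}, $\Psi$ has a zero with $a\in P'$ and $(\xi,\beta,h)$ arbitrarily small. Put $g=g_0\exp\xi$, so that $A^g=A_0+\beta$ takes values in $\g_{\geq-1}$. The form $\beta$ is small and vanishes along $S$ to order at least $m-c\geq c$. So each $u_i$ is multiplied by a function close to $1$ on $Z$. Thus $gB$ is an oper structure on $Z^\circ$, with the same branch points and the prescribed jets.

It remains to extend $gB$ over $\Delta$. On $\Sigma$, the form $\mathsf n_\xi^{-1}d\mathsf n_\xi=A^{\sigma\mathsf n_\xi}$ is $B$-gauge equivalent to $A^g$. It therefore takes values in $\nn_-\cap\g_{\geq-1}=\g_{-1}$, and
\[
  \mathsf n_\xi^{-1}d\mathsf n_\xi=w(\xi)=h+a .
\]
The right-hand side is meromorphic in $\Delta^\circ$, with poles only at the centers. Since $\mathsf n_\xi$ is single-valued on each annulus, it extends to a single-valued solution on each punctured disc. Choose a faithful representation in which $N_-$ is lower unitriangular. By induction on the distance from the diagonal, each entry of $\mathsf n_\xi$ is a single-valued primitive of a meromorphic form, and is therefore meromorphic. Since $G/B$ is projective, $\sigma\mathsf n_\xi B$ extends holomorphically across the centers.

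We have obtained a holomorphic, hence algebraic, map $X\to G/B$. It satisfies Definition~\ref{def:oper}, since it does so on $Z^\circ$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Let $x\notin Z$ be a pole of $A$. By \cite[Theorem~1]{FZ}, every $G$-connection over $\C((z))$ has an oper structure. Proposition~\ref{prop:convergent} then gives a holomorphic one near $x$. Add to $Z$ a small closed disc around $x$ that contains no branch point of this structure, and extend $\varphi$ accordingly. Do this for each such pole. If $Z$ is still empty, take for $Z$ a small disc with the oper structure $\sigma\exp(zf)B$, where $\sigma$ is a flat frame; it has no branch points. If the added discs are small, $W$ still meets every component of $X\setminus Z$.

Choose one point $x_j\in W$ in each of these components. Proposition~\ref{prop:extension} applies to $Y=X\setminus\{x_1,\dots,x_s\}$. It approximates $\varphi$ by an oper structure on $Y$ with no new branch points. Now apply Proposition~\ref{prop:filling}, with discs whose closures lie in $W\setminus Z$.
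\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:weak}]
Suppose first that $k=\C$. By Proposition~\ref{prop:convergent}, we may assume that each $\widehat\varphi_x$ converges. Theorem~\ref{thm:weak} then follows from Theorem~\ref{thm:runge}, with $W=X$ and with $Z$ a union of small discs around the points of $S$.

In general, all the data are defined over a countable algebraically closed subfield $k_0\subset k$, which we embed in $\C$. Consider the scheme of morphisms $X\to G/B$, which is locally of finite type over $k_0$. The conditions on the jets, and the condition that $A^g$ take values in $\g_{\geq-1}$, are closed. The conditions $u_i\neq0$ are open. The resulting locally closed subscheme has a $\C$-point, so it has a $k_0$-point. This proves Theorem~\ref{thm:weak}. Taking $S=\varnothing$ gives Theorem~\ref{thm:main}.
\end{proof}

\section{Open Riemann surfaces}\label{sec:open}
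New branch points arise only in Proposition~\ref{prop:filling}. On an open surface that step is not needed.

\begin{proof}[Proof of Theorem~\ref{thm:open}]
(1) Let $Y$ be the surface. After trivializing the bundle, the connection is a holomorphic form $A$. Choose an exhaustion of $Y$ by connected bordered domains $Z_j\subset Z_{j+1}^\circ$ such that $Z_0$ is a small disc and no $Y\setminus Z_j$ has a relatively compact component. Near $Z_0$, let $\varphi_0=\sigma\exp(zf)B$, where $\sigma$ is a flat frame.

Suppose that $\varphi_j$ is an oper structure near $Z_j$ without branch points. Apply Proposition~\ref{prop:extension} to $Z_j\subset Z_{j+2}^\circ$. It gives an oper structure $\varphi_{j+1}$ near $Z_{j+1}$, without branch points, and as close to $\varphi_j$ on $Z_j$ as we wish.

The condition that $A^g$ take values in $\g_{\geq-1}$ passes to locally uniform limits. By the Cauchy estimates, for each $j\geq1$ there is $\varepsilon_j>0$ with the following property. If a holomorphic map on $Z_j^\circ$ satisfies this condition and lies within $\varepsilon_j$ of $\varphi_j$, then its forms $u_i$ have no zeros on $Z_{j-1}$. Choose the successive errors so small that the sum of all errors made after the construction of $\varphi_j$ is less than $\varepsilon_j$, for every $j$. Then the maps $\varphi_j$ converge to an oper structure on $Y$ without branch points.

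(2) There is an algebraic $G$-oper on $U$ without singular points, for instance the one induced from a projective connection \cite[Section~3]{BD}. Let $E_B$ be its $B$-bundle. In a holomorphic trivialization of $E_B$, its connection has the form $\theta+\beta_1$, with $\theta$ regular everywhere. Adding an algebraic section of $\bb_{E_B}\otimes\Omega_U$ gives another algebraic oper without singular points. Since $U$ is affine, the algebraic sections of this bundle are dense among the holomorphic ones, for uniform convergence on compact sets.

Let $A$ be a holomorphic connection on $U$ with the given monodromy. Repeat the proof of Proposition~\ref{prop:extension} with $Y=U$, with $Z=Z_0$ and $\varphi=\varphi_0$ as in (1), with $S=\varnothing$, and with this form $\theta$. Replace $P'$ by the set of $\beta$ for which $\beta_0+\beta-\beta_1$ is the restriction of an algebraic section. This is still a dense affine subspace of $P$. The connection $A'$ produced by the proof is then an algebraic oper on $U$. It is holomorphically gauge equivalent to $A$, so it has the given monodromy.
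\end{proof}

\end{document}
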